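# Free-Magnon Spectrum of Quantum Ferrimagnetic Chains with Alternating Spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complete low-lying level structure of long Heisenberg rings with alternating spins $1$ and $1/2$, and of all rings with spins $S-s\ge1$. No small parameter is used. On a ring of $L$ cells, lowering the total spin by $n$ costs an energy of at least $cn/L^2$, and the gap above the ground multiplet is of order $L^{-2}$. In units of this gap the levels converge to the integers $j_1^2+\dots+j_n^2$, with the multiplicities, spins and momenta of free bosons. The proof maps the ferromagnetic excitations onto the diffusion of unpaired spins among fluctuating valence bonds.

## I. INTRODUCTION

Heisenberg chains in which two different spins alternate are the simplest quantum ferrimagnets. For spins $1$ and $1/2$, Brehmer, Mikeska and Yamamoto [1] used spin waves, series expansions and Monte Carlo data to find a gapless quadratic branch and a gapped branch (see also [2]). Later numerical work [3,4] and higher-order spin-wave theory [5] refined this picture. Reference [3] gives $1.759$ for the gap and $0.37$ for the curvature of the lower branch, and also reports a two-magnon bound state. The ground-state spin [6] and long-range order [7] are known rigorously.

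The low-lying spectrum has been controlled rigorously for the ferromagnet. Correggi, Giuliani and Seiringer [8] bounded the energy by the deficit of total spin, and Nachtergaele, Spitzer and Starr [9] justified linear spin-wave theory on the scale of the gap. These proofs need a ground state that minimizes each bond separately, which a ferrimagnet does not have. Here we obtain both results for the ferrimagnet.

We consider the periodic chain
$$H=\sum_{r=1}^L(\mathbf S_r\cdot\mathbf s_r+\mathbf s_r\cdot\mathbf S_{r+1}),\qquad (S,s)=(1,\tfrac12)\ \text{ or }\ S-s\ge1. \tag{1}$$
Let $M$ be the magnetization and $E(\mathcal S)$ the lowest energy at total spin $\mathcal S$. By the Lieb–Mattis theorem [6], the ground states form one multiplet of spin $M_0=(S-s)L$, and $E(\mathcal S)$ increases for $\mathcal S\ge M_0$. Write $E_0=E(M_0)$, and let $\gamma_L$ be the gap above this multiplet.

**Theorem.** *There are $c,C>0$, depending only on $S$ and $s$, such that the following holds for large $L$.*

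**(a)** *For all $1\le n\le M_0$,*
$$E(M_0-n)-E_0\ge cn/L^2 .$$
*Every excited level of spin at least $M_0$ lies at least $c$ above $E_0$.*

**(b)** $c/L^2\le\gamma_L\le C/L^2$.

**(c)** *Fix a non-integer $K>0$. For $L\ge L(K)$, the multiplets with $E-E_0<K\gamma_L$ correspond one-to-one to the multisets $\{j_1,\dots,j_n\}$ of nonzero integers with $\sum j_i^2<K$. Such a multiplet has spin $M_0-n$ and momentum $(2\pi/L)\sum j_i$ relative to the ground state, and*
$$\frac{E-E_0}{\gamma_L}\longrightarrow j_1^2+\dots+j_n^2\qquad(L\to\infty). \tag{2}$$

For example, near $4\gamma_L$ there are exactly seven multiplets: five of spin $M_0-4$ and two of spin $M_0-1$.

Section II introduces the tools. Section III establishes the antiferromagnetic gap, which we need as an input. The theorem is proved in Section IV, and Section V contains our conclusions.

## II. LOOPS AND STABLE POLYNOMIALS

Split the two kinds of spins into $2S$ and $2s$ spins $1/2$, forming sets $\mathcal A$ and $\mathcal B$. Couple each $a\in\mathcal A$ to each $b\in\mathcal B$ on a neighboring site. *Physical* states are symmetric within every site. The Lieb–Mattis theorem applies to the enlarged system, whose lowest state for each $M$ is unique and physical.

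Rotate $\mathcal B$ by $\pi$ about the $z$ axis. Encode states as multiaffine polynomials in which $x_a$ or $y_b$ marks a down spin. The singlet is then $x_a+y_b$, and $H=\text{const}-\frac12\sum Q_{ab}$, where $Q_{ab}$ is twice the singlet projector:
$$Q_{ab}\,(x_a+\alpha)(y_b+\beta)=(x_a+y_b)(\alpha+\beta). \tag{3}$$
We write $\bar H=H-E_0$. Brackets $\langle\cdot\rangle$ refer to the normalized ground state $\psi_0$ with $M=M_0$.

Up to a factor, $e^{-tH}$ is the average of the time-ordered product of the $Q_{ab}$ over a Poisson process of *bars*, of rate $1/2$ on each edge [10]. A bar joins the two world lines below it, and also the two above it. The lines form:

- closed loops, each of weight $2$;
- *arcs*, which join $\mathcal A$ to $\mathcal B$ on one time boundary;
- *crossing lines*, which join $\mathcal A$ to $\mathcal A$, or $\mathcal B$ to $\mathcal B$, on opposite boundaries.

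Adding a bar changes the number of loops by at most one.

A polynomial is *stable* if it has no zero with all variables in the open right half-plane. For homogeneous polynomials the upper half-plane may be used instead. We use three known facts.

- **(S1)** If the kernel $\sum T_{\sigma\sigma'}z^\sigma z'^{\sigma'}$ of an operator $T$ is stable, then $T$ maps stable polynomials to stable ones or to zero, also in the presence of further variables. The same holds for limits, derivatives in nonnegative directions, identifying variables and setting them to zero [11].
- **(S2)** A homogeneous multiaffine stable $P$ with nonnegative coefficients obeys $\partial_i\partial_j\log P\le0$ at positive arguments. A quadratic form with nonnegative coefficients and exactly one positive eigenvalue is stable [12].
- **(S3)** Let $P$ be homogeneous and stable, with nonnegative coefficients. Then $\Lambda(P)=\{z:P(z+v)>0\text{ for all }v\ge0\}$ is a convex cone. On it, $\log P$ is concave, and each $\partial_j\log P$ is nonnegative and nonincreasing in every variable [13,14].

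After inversion of the primed variables, the kernel of $1+\lambda Q_{ab}$ is $(x+x')(y+y')+\lambda(x+y)(x'+y')$. The eigenvalues of this form are proportional to $1+\lambda,-\lambda,-1,0$, so it is stable for $\lambda\ge0$. By the Trotter formula, the kernel of $e^{-tH}$ is stable, and hence so is $\psi_0$.

This is a form of the Suzuki–Fisher theorem [15]. That theorem has recently been used to prove gaps induced by a field [16,17], which in the present setting would be a staggered field. There is no such field in (1).

## III. THE ANTIFERROMAGNETIC BRANCH

We show that $\Delta=E(M_0+1)-E_0$ is bounded below uniformly in $L$.

### A. The case $S-s\ge1$

Let $\psi_1$ be the lowest state with $M=M_0+1$. The polynomial $\psi_0+\lambda\sum_b\partial_{y_b}\psi_0$ is stable in $(x,y,\lambda)$. Applying $e^{-tH}$, rescaling $\lambda$ and letting $t\to\infty$ shows that $\psi_0+\lambda\psi_1$ is stable. By (S3), $\psi_0/\psi_1$ is concave at positive arguments, so $f=\psi_1/\psi_0$ is convex there.

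In this subsection we identify the variables on each site. With $w=x_a+y_b$,
$$H=\text{const}-\sum_{\langle ab\rangle}\Big[w(s\partial_{x_a}+S\partial_{y_b})-\tfrac12w^2\partial_{x_a}\partial_{y_b}\Big].$$
Both states have highest weight, so they are invariant under $x\to x+\alpha$, $y\to y-\alpha$. When all $x_a$ equal $x$, their degrees and translation symmetry therefore force
$$\psi_0\propto\prod_b(x+y_b)^{2s},\qquad f=\frac1L\sum_b\frac1{x+y_b},$$
after normalizing $f$. At $x=0$, $y=1$ the two eigenvalue equations give
$$\Delta=2(S-s)+\tfrac12\sum_{\langle ab\rangle}f_{x_ay_b}.$$

At this point $f_{y_by_{b'}}=2\delta_{bb'}/L$ and $f_{x_a}=-1/L$. As a function of $x_a$ alone, $f$ maps the upper half-plane into the lower one, and its poles lie in $(-\infty,-1]$. Partial fractions give $f_{x_ax_a}\le2|f_{x_a}|=2/L$. For the two neighbors $b,b'$ of $a$, convexity now yields $|f_{x_ay_b}+f_{x_ay_{b'}}|\le\sqrt8/L$. Hence
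$$\Delta\ge2(S-s)-\sqrt2>0 .$$

### B. The case $(S,s)=(1,\frac12)$

Weight the bars in $[0,t]$ by $2^{\#\text{loops}}$, and let $m$ be the number of crossing $\mathcal B$-lines. We first show that $m$ has small density, and then that $m=0$ with overwhelming probability.

**Step 1.** *For every $\varepsilon>0$, we have $\mathbb E m\le\varepsilon L$ once $t$ and $L$ are large enough.*

At each time, the arcs formed by earlier bars define a partial matching of $\mathcal A$ with $\mathcal B$. It leaves at least $m$ spins of $\mathcal B$ unmatched. Given the past, each bar has rate between $1/4$ and $1$. Let $\ell_a,\ell_b$ be the bond lengths, with $\ell=\infty$ for an unmatched spin. Let $\bar{\mathbb P}$ be the time-averaged law.

A bar raises $\sum_b\min(\ell_b,R)$ by at most $2$. It lowers this sum by at least $R-1$ if $\ell_a,\ell_b\ge R$. For neighbors $a,b$ and large $R$, therefore,
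$$\bar{\mathbb P}(\ell_a,\ell_b\ge R)\le C(1/R+1/t). \tag{4}$$

This extends to any fixed pair $a,b$, with $C$ depending on their distance. An event $\mathcal E$ concerning the partners of at most four spins is left at a bounded rate. So if a given bar turns $\mathcal E'$ into $\mathcal E$, then $\bar{\mathbb P}(\mathcal E')\le C\bar{\mathbb P}(\mathcal E)+C/t$. Take $a',b'$ on the next two sites from $b$ towards $a$. The bars $(a',b')$ and $(a',b)$, in this order, move the end of the long bond from $b$ to $b'$. Induction on the distance gives (4).

Now take a local limit of $\bar{\mathbb P}$ as $t,L\to\infty$, counting spins whose partners escape to infinity as unmatched. The limit is translation invariant. Almost surely some $\mathcal A$ spin is unmatched, since $\mathcal A$ has twice the density of $\mathcal B$. By (4), almost surely no $\mathcal B$ spin is unmatched. This proves the claim.

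**Step 2.** The following is a variant of the barrier method of Marcus, Spielman and Srivastava [14].

*Let $P$ be as in (S3) and affine in each of $x,x'$. Suppose its contraction $\tilde P=(\partial_x+\partial_{x'})P|_{x=x'=0}$ is nonzero. Let $(g/2,g/2,z)\in\Lambda(P)$ with $g>0$, and suppose that at this point*
$$g\,(\partial_x+\partial_{x'})\log P\le1. \tag{5}$$
*Then $z\in\Lambda(\tilde P)$, and $\partial_j\log\tilde P(z)\le\partial_j\log P(g/2,g/2,z)$ for each remaining variable.*

Along $x=x'=g/2+u$, write $P=P_0(1+\rho_1u)(1+\rho_2u)$. Here $\rho_i\ge0$ and $0<g(\rho_1+\rho_2)\le1$. The contraction is the $u$-derivative at $u=-g/2$, namely $P_0(\rho_1+\rho_2-g\rho_1\rho_2)>0$. Condition (5) persists when $z$ increases, so $z\in\Lambda(\tilde P)$.

On the same line, $\phi=\partial_j\log P$ maps the upper half-plane into the closed lower one. Thus $\phi(u)=\phi(0)-\sum_ic_iu/(1+\rho_iu)$ with $c_i\ge0$. Differentiating $\phi P$ at $u=-g/2$ gives
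$$\partial_j\tilde P=\phi(0)\tilde P-P_0\big[c_1(1-g\rho_2)+c_2(1-g\rho_1)\big]\le\phi(0)\tilde P,$$
as claimed.

**Step 3: doubling the time.** Apply $e^{-tH}$ to $\prod(\hat x_a+x_a)\prod(\hat y_b+y_b)$, acting on the hatted variables. Then put $\hat x_a=X$ and $\hat y_b=Y$. By (3), the result is proportional to the homogeneous stable polynomial
$$\mathcal K_t(X,Y;x,y)=\mathbb E\Big[(X+Y)^{L-m}\prod_{\text{arcs}}(x_a+y_b)\prod_{a\text{ crossing}}(x_a+X)\prod_{b\text{ crossing}}(y_b+Y)\Big],$$
where the products refer to the lower boundary. By the semigroup law and time reflection, contracting all pairs $(x_a,x'_a)$ and $(y_b,y'_b)$ in
$$P=\mathcal K_t(X,Y;x,y)\,\mathcal K_t(X,Y;x',y')$$
gives a positive multiple of $\mathcal K_{2t}(X,Y;X,Y)$.

For uniform $x,y$, the polynomial $\mathcal K_t$ has only real zeros in $y$. Hence
$$\mathcal K_t=[(x+X)(X+Y)(x+y)]^L\prod_{j=1}^L(1-p_ju),\qquad u=1-\frac{(x+X)(y+Y)}{(X+Y)(x+y)}, \tag{6}$$
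with $0\le p_j<1$ and $\sum p_j=\mathbb Em\le\varepsilon L$. We work at
$$x=x'=\tfrac38,\qquad y=y'=\tfrac12,\qquad X=\tfrac{11}2,\qquad Y=w-X .$$
Then $u=(235-40w)/(7w)$. The point lies in $\Lambda(P)$ whenever
$$w>w_t:=W(\max_jp_j),\qquad W(p)=\frac{235p}{7+40p}<5 .$$

We shall use one error estimate twice. Consider at most $2L$ numbers $q_j\ge0$ with $\sum q_j\le\eta L$. Let $u$ be $(235-40w)/(7w)$ or $(55-5w)/(6w)$, and suppose $q_ju<1$ for all $w>w_0>0$. For $w_0<w\le\frac{11}2$ we then have $0\le q_ju\le w_0/w$, so
$$\mathrm{err}:=\frac1L\sum_j\frac{q_ju}{1-q_ju}\le C\,\frac{\min(\eta,w_0)}{w-w_0}. \tag{7}$$
We take $\eta=C/\log(1/\varepsilon)$ with $\varepsilon$ small.

*Contraction of $\mathcal A$.* By symmetry and (6), the left side of (5) for each pair $(x_a,x_a')$ is at most
$$\tfrac34\big(\tfrac8{47}+\tfrac87+\mathrm{err}\big)\le\tfrac{324}{329}+\mathrm{err}.$$
This is below $1$ at $w'=w_t+K_1\min(\eta,w_t)$, where $K_1$ is a large absolute constant. Step 2 therefore contracts all these pairs in succession. For $w\ge w'$, the remaining point lies in $\Lambda(G)$, where $G$ is the resulting polynomial.

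*Contraction of $\mathcal B$.* The two factors of $P$ are averages over independent bar configurations. Let $k$ count the $\mathcal A$ spins lying on a lower arc in both. For uniform $y=y'$,
$$G=[(X+Y)(y+X)]^{2L}\,\mathbb E\big[\theta^k\zeta^{m+m'}\big],\qquad \theta=\frac{4yX}{(y+X)^2},\quad \zeta=\frac{2X(y+Y)}{(X+Y)(y+X)} .$$
At our point, $\theta=11/36$ and $1-\zeta=(55-5w)/(6w)$.

First consider $G_0(y)=(y+X)^{2L}\mathbb E\theta^k$, which is proportional to $G$ at $Y=X$. Its zeros are real, so $\mathbb E\theta^k=\prod_{j\le L}(1-r_j+r_j\theta)$ with $r_j\in[0,1]$.

Each $a$ lies on a lower arc with probability $\rho=\frac12-O(\varepsilon)$. If $\Gamma$ is the covariance matrix of these events, then $\operatorname{Var}k=\sum\Gamma_{aa'}^2+2\rho^2\sum\Gamma_{aa'}\ge\sum\Gamma_{aa}^2$. Up to errors $O(\varepsilon L)$, it follows that $\sum r_j=L/2$ and $\sum r_j(1-r_j)\ge L/8$. Jensen's inequality with weights proportional to $1-r_j$ gives
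$$\varrho:=\frac\theta L\,\partial_\theta\log\mathbb E\theta^k=\frac1L\sum_j\Big[r_j-\frac{(1-\theta)r_j(1-r_j)}{1-(1-\theta)r_j}\Big]\le\frac{1+\theta}{3+\theta}+O(\varepsilon)=\frac{47}{119}+O(\varepsilon).$$
Consequently
$$L^{-1}(\log G_0)'(\tfrac12)=\tfrac13+\tfrac53\varrho\le\tfrac{354}{357}+O(\varepsilon). \tag{8}$$

Since $G$ also has only real zeros in $Y$,
$$G=(X+Y)^{2L}G_0(y)\prod_j\big[1-q_j(1-\zeta)\big],\qquad q_j=q_j(y)\in[0,1).$$
Here $\sum q_j$ is the mean of $m+m'$ under the tilt $\theta^k$. At $y=\frac12$ this tilt has density at most $(36/11)^L$. Also $\mathbb E\varepsilon^{-(m+m')}\le e^{2L}$ by (6). Jensen's inequality gives $\sum q_j\le\eta L$.

For $w'<w\le\frac{11}2$, the product over $j$ is thus at least $e^{-L\,\mathrm{err}}$ at $y=\frac12$. At $y=\frac12+\delta$, with $\delta=10^{-3}$, all its factors lie in $(0,1]$. Concavity of $\log G$ and $\log G_0$, together with (8), bounds the left side of (5) at $y=\frac12+\delta$ by
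$$(1+2\delta)\big(\tfrac{354}{357}+O(\varepsilon)+\mathrm{err}/\delta\big).$$
This is below $1$ at $w''=w'+K_1\min(\eta,w')$. Step 2 now contracts all of $\mathcal B$.

*Iteration.* We have shown that $\mathcal K_{2t}(X,Y;X,Y)>0$ for $w\ge w''$. By (6), $\max p_j(2t)<w''^2/(11-w'')^2$. So, with an absolute constant $K_2$,
$$w_{2t}\le \chi\big(w_t+K_2\min(\eta,w_t)\big),\qquad \chi(w)=\frac{235w^2}{847-154w+47w^2}\le\min\Big(0.96\,w,\frac{w^2}3\Big).$$
Fix $\varepsilon$ so small that $25K_2\eta(1+K_2)^2<1$, and start at a time supplied by Step 1. The linear bound brings $w_t$ below $25K_2\eta$ after a bounded number of doublings. The quadratic bound then gives $\max p_j\le Ce^{-ct}$ along these times, uniformly in $L$.

Configurations with $m=0$ annihilate the sector $M_0+1$. The total weight of all configurations is the Néel expectation of $e^{-tH}$, which is at most $e^{-tE_0}$. Hence $e^{-t\Delta}\le C_L\mathbb P(m\ge1)\le C_L'e^{-ct}$. Letting $t\to\infty$ at fixed $L$ gives $\Delta\ge c$.

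### C. The sector $M=M_0$ and spin correlations

Write the kernel of $e^{-t[\bar H-\Delta(M-M_0)/2]}$ as $\mathcal T=\sum_d\mathcal T_d(z,z')$, where $d$ counts down spins. For positive $z,z'$, stability implies that $\sum_d\mathcal T_d\lambda^d$ has only negative zeros. As $t\to\infty$, Newton's inequalities show that the lowest energy is convex in $M$; this argument appears in [17]. Thus all sectors other than $M_0$ contribute $O(e^{-t\Delta/2})$ to $\mathcal T$.

Inverting $z'$ makes $\mathcal T$ homogeneous, so (S2) gives $\partial_{z_i}\partial_{z'_j}\log\mathcal T\ge0$. The sum $\sum z_iz'_j\partial_{z_i}\partial_{z'_j}\log\mathcal T$ is the variance of $d$. Each of its terms is therefore $O(e^{-t\Delta/2})$.

Suppose the first excited level in the sector $M_0$ had energy $g<\Delta/2$, with real orthonormal eigenvectors $\phi_l$. At $z=z'$, the coefficient of $e^{-gt}$ in $\partial_{z_i}\partial_{z_i'}\log\mathcal T$ is $\sum_l[\partial_i(\phi_l/\psi_0)]^2$. It would have to vanish for all $i$ and $z$, which is impossible.

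The gap within the sector $M_0$ is thus at least $\Delta/2$. This proves the second statement of (a).

It also follows that $H-\Delta M/2$ has the unique ground state $\psi_0$ and a uniform gap. Such ground states of finite-range Hamiltonians cluster exponentially [18]. For the raising and lowering operators of any two spins $1/2$, therefore,
$$0\le\langle\sigma_p^+\sigma_q^-\rangle\le Ce^{-c\,\mathrm{dist}(p,q)}. \tag{9}$$

## IV. THE FERROMAGNETIC BRANCH

### A. Valence bonds as a Markov chain

Let $\pi$ match all of $\mathcal B$ into $\mathcal A$. It leaves $N=2M_0$ spins *unpaired*. Let $|\pi;v\rangle$ be the product of the singlets $x_a+y_b$ of $\pi$ with a state $v$ of the unpaired spins. Write $|\pi\rangle$ when these are all up. Such states are familiar from projector Monte Carlo methods [19].

If $a$ and $b$ are matched, $Q_{ab}$ multiplies the state by $2$. Otherwise it bonds them and joins their former partners, producing a matching $\pi^{ab}$. If $a$ was unpaired, its spin state passes to the former partner of $b$.

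The Perron–Frobenius theorem for this action gives $\psi_0=\sum\varphi(\pi)|\pi\rangle$ with an eigenvector $\varphi\ge0$. We take $\varphi$ invariant under translations and under permutations within sites. The overlap $\langle\pi'|\pi\rangle$ equals $2^{\#\text{loops}}$, and $h(\pi)=\langle\psi_0|\pi\rangle$ is a positive left eigenvector. The rates
$$c(\pi\to\pi^{ab})=\frac{h(\pi^{ab})}{2h(\pi)}\in[\tfrac14,1] \tag{10}$$
define a Markov chain $\pi_t$ with stationary law $\mu=\varphi h$.

The stationary chain is a marginal of the *loop measure*. This gives weight proportional to $\varphi(\pi_0)\varphi(\pi')2^{\#\text{loops}}$ to a lower matching $\pi_0$, the bars, and an upper matching $\pi'$.

To a state $\Phi$ we attach a state $F(\pi)$ of the unpaired spins by
$$\langle v,F(\pi)\rangle=\langle\pi;v|\Phi\rangle/h(\pi).$$
It has the same total spin and magnetization as $\Phi$. The state $e^{-t\bar H}\Phi$ corresponds to
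$$P_tF(\pi)=\mathbb E_\pi F(\pi_t), \tag{11}$$
where unpaired spins are identified along their trajectories. Let $\mathcal G$ be the generator of $P_t$.

The map $\Phi\mapsto F$ is injective on total spins at most $M_0$. Indeed, a state that is not fully symmetric has a nonzero contraction with some $\mathcal A$–$\mathcal B$ singlet. This contraction preserves total spin, so it can be repeated until $\mathcal B$ is exhausted.

### B. Mixing and density of unpaired spins

Call a probability *negligible* if it decays faster than every power of $L$. We need three properties of the chain.

**Mixing.** For a suitable constant $C_0$ and every function $g$,
$$\sup_\pi\|P_{C_0L}(\pi,\cdot)-\mu\|_{\rm TV}\le e^{-L},\qquad \mathbb E_\mu|P_tg-\mathbb E_\mu g|\le CL^2e^{-ct}\|g\|_\infty. \tag{12}$$

The bars in $[t/2,t]$ determine $\pi_t$ unless they contain a crossing $\mathcal B$-line. Flipping the spins along such a line shows that its stationary probability, for given ends $b,b'$, is at most
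$$2\langle\sigma_b^-e^{-t\bar H/2}\sigma^+_{b'}\rangle\le2e^{-t\Delta/2}.$$

A function of these bars, bounded by $1$, has expectation $\langle\psi_0|Oe^{-t\bar H/2}|\pi\rangle/h(\pi)$ when the chain starts at $\pi$. The operator $O$ is dominated entrywise by $e^{-t\bar H/2}$, so $\|O\|\le1$. Since $\||\pi\rangle\|/h(\pi)\le2^{|\mathcal B|}$, Section III C gives
$$\big\|e^{-t\bar H}|\pi\rangle/h(\pi)-\psi_0\big\|\le2^{|\mathcal B|}e^{-t\Delta/2}. \tag{13}$$
This proves the first bound. For the second, replace $|\pi\rangle/h(\pi)$ by $\sum\varphi(\pi)g'(\pi)|\pi\rangle$ with $|g'|\le1$. This vector is dominated entrywise by $\psi_0$, so its norm is at most $1$.

**Short bonds.** Fixing the spins on one loop gives $\mu(a\text{ is matched to }b)\le2\langle\sigma_a^+\sigma_b^-\rangle$. By (9), outside a negligible event, all bonds of the stationary chain stay shorter than $\log^2L$ up to time $L^3$. Three consequences hold outside negligible events.

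- An interval of $\ell$ cells contains $2(S-s)\ell+O(\log^2L)$ unpaired spins.
- During a time $t_1=\log^2L$, no unpaired spin moves farther than $\log^5L$.
- In the overlap of $\pi_t$ with the upper matching $\pi'$, every open line has its ends within distance $\log^2L$. This uses (9) again, since distinct ends $a,a'$ have probability at most $\langle\sigma_{a'}^+\sigma_a^-\rangle$.

**Rare holes.** For any $\ell$ consecutive $\mathcal A$ sites,
$$\mu(\text{none of them carries an unpaired spin})\le Ce^{-c\ell^2}. \tag{14}$$

Let $\mathcal X$ be the $\mathcal A$ spins of this interval at least $(S-s)\ell/(4S)$ cells from its ends. Let $\mathcal Y$ be the $\mathcal B$ spins outside it. For large $\ell$, counting shows that the event forces $k\ge c\ell$ bonds between $\mathcal X$ and $\mathcal Y$.

By (S1), the polynomial
$$\Big\langle\prod_{a\in \mathcal X}(1+\lambda\sigma_a^+)\prod_{b\in \mathcal Y}(1+\lambda\sigma_b^-)\Big\rangle=\sum_kz_k\lambda^{2k}$$
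is stable. Its zeros in $\lambda^2$ are negative, so $z_k\le z_1^k$; this is an inequality of Newman's type [20]. Fixing the spins on at most $k$ loops bounds the probability of $k$ such bonds by $2^kz_k$. Finally, $z_1\le Ce^{-c\ell}$ by (9), which proves (14).

### C. Lower bound in every spin sector

Let $\Phi$ be physical, with
$$\sup_\pi|F|=1,\qquad\sup_\pi|\mathcal GF|\le\gamma. \tag{15}$$
Start the chain at a maximum of $|F|$. Then (12) gives
$$\mathbb E_\mu|F|\ge1-C_0L\gamma-e^{-L}. \tag{16}$$

Put $w=P_1F$, so that $|w-F|\le\gamma$. Number the unpaired spins of $\pi$ in an interval $I$ from left to right, and let $R_{ij}$ exchange two of them. The central estimate is
$$\mathbb E_\mu D_I\le C\sqrt{|I|\gamma},\qquad D_I=\sum_i|(1-R_{i,i+1})w| . \tag{17}$$

To prove it, note that an unpaired spin at $a$ can be moved to a spin $a'$ of the next $\mathcal A$ site. The bars $(a',b)$ and $(a,b)$ do this, with $b$ in between. If spins $i$ and $i+1$ are $d$ cells apart, $2d$ such bars bring them to the same site. Since $2S\ge2$, spin $i+1$ need not be disturbed.

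Realize the chain by Poisson clocks of rate $1$ with uniform acceptance marks. Consider the edges touching the $d+1$ sites of $\mathcal A$ involved. Let $\Omega_i$ be the event that their only rings in $[0,1]$ are the prescribed ones, in order, with marks below $1/4$. By (10) these rings are accepted, and
$$p_i:=\mathbb P(\Omega_i)\ge e^{-C(d+1)\log(d+2)}.$$
Thus (14) gives $\mathbb E_\mu\sum_ip_i^{-1}\le C|I|$.

Since $\Phi$ is physical, $F(\pi_1)$ is invariant under $R_{i,i+1}$ on $\Omega_i$. Therefore
$$|(1-R_{i,i+1})w|\le2\big|\mathbb E_\pi[F(\pi_1)\mid\Omega_i]-w\big| .$$
Events whose indices agree modulo $2S+1$ involve disjoint clocks and are independent. Bessel's inequality in each class gives
$$\sum_ip_i|(1-R_{i,i+1})w|^2\le C\,\mathbb E_\pi|F(\pi_1)-w|^2 .$$
The $\mu$-average of the variance on the right is $\mathbb E_\mu(|F|^2-|w|^2)\le2\gamma$. The Cauchy–Schwarz inequality now yields (17).

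Suppose $I$ contains $q$ unpaired spins. On their states of total spin $q/2-n$, the operator $\sum_{i<j}(1-R_{ij})$ equals $n(q+1-n)\ge nq/2$. Writing $R_{ij}$ in terms of adjacent exchanges gives $|(1-R_{ij})w|\le2D_I$. So the components $w_n$ of $w$ with these total spins satisfy
$$\sum_nn|w_n|^2\le2qD_I^2. \tag{18}$$

Now let $\Phi$ be an eigenstate of spin $M_0-n$ and excitation energy $\gamma$. Take $I$ to be the whole chain. Equations (16)–(18) give
$$1-C_0L\gamma-e^{-L}\le\gamma+CL\sqrt{\gamma/n}.$$
Since $n\le(S-s)L$, this implies $\gamma\ge cn/L^2$. Part (a) is proved.

### D. Diffusion of the unpaired spins

Let $A=\sum_re^{2\pi ir/L}(S_r^-+s_r^-)$, in the unrotated frame. Then
$$\langle A^\dagger A\rangle\ge\langle[A^\dagger,A]\rangle=N,\qquad \langle A^\dagger\bar HA\rangle\le\langle[A^\dagger,[H,A]]\rangle=O(1/L).$$
From now on, $\gamma$ denotes the lowest excitation energy with $M=M_0-1$ and the momentum of $A\psi_0$. This estimate and (a) give
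$$c/L^2\le\gamma\le C/L^2. \tag{19}$$
Let $\xi_u\in\mathbb T=\mathbb R/\mathbb Z$ be the position of the unpaired spin $u$, divided by $L$.

**The eigenfunction is a plane wave.** Take $F$ for this eigenstate, with $\sup|F|=1$. Write $F=N^{-1/2}\sum_uF_u|u\rangle$, where $|u\rangle$ has spin $u$ down, and likewise for $w$.

Let $I_r$ consist of the cells within $\sqrt L$ of cell $r$. Let $g_r(\pi)$ be the value $w_u$ at its first unpaired spin, or zero if there is none. By (17),
$$\mathbb E_\mu\max_{u\in I_r}|F_u-g_r|\le CL^{-1/4}.$$
A spin starting at $r$ remains in $I_r$ for the time $t_1$, and $F=e^{\gamma t_1}P_{t_1}F$. Apply the second bound in (12) both to $g_r$ and to the maximum above. Outside a negligible set of $\pi$, we get $F_u=\mathbb E_\mu g_r+o(1)$ for all $r$ and all $u$ at $r$. Translation covariance and (16) then give
$$F_u(\pi)=\kappa\,e^{2\pi i\xi_u}+o(1),\qquad|\kappa|\to1, \tag{20}$$
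uniformly outside that set.

**One spin performs Brownian motion.** Follow a uniformly chosen unpaired spin in the stationary chain. Put $Z_\tau=e^{2\pi i\xi_u(t)}$ with $t=\tau/\gamma$. By (11), $e^\tau F_u(\pi_t)$ is a martingale, and $|F_u|\le\sqrt N$. The total jump rate is $O(L)$, so (20) holds throughout any bounded range of $\tau$ outside a negligible event.

For bounded stopping times $\tau$, this gives
$$\mathbb E|Z_{\tau+\delta}-Z_\tau|^2=2(1-e^{-\delta})+o(1).$$
Hence $Z$ is tight by Aldous's criterion [21]. Its jumps tend to zero, so every limit is continuous. In the limit, $|Z|=1$ and $e^\tau Z_\tau$ is a martingale.

Write $Z=e^{i\vartheta}$. Itô's formula shows that $\vartheta$ is a local martingale with quadratic variation $2\tau$. By Lévy's theorem, $\xi_u$ converges to Brownian motion on $\mathbb T$ with generator $(2\pi)^{-2}\partial_\xi^2$ and uniform initial law.

**Different spins decouple.** Fix intervals $I,I'\subset\mathbb T$ and $\tau>0$. Let $\nu$ be the fraction of crossing lines in the loop measure that start in $I$ and end at an unpaired spin of $\pi'$ in $I'$. We show that $\nu$ concentrates at its mean.

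Condition on $\pi_0$ and $\pi'$. Put the unpaired spins starting in $I$ down and the others up, apply $e^{-tH}$, and contract with the singlets of $\pi'$. The result is the generating polynomial of their set of endpoints, and it is stable by (S1). By (S2), the endpoint indicators are negatively correlated, as for the exclusion process [22]. Hence $\operatorname{Var}(\nu\mid\pi_0,\pi')\le1/N$.

Let $t_2=C_0L$, so that $\gamma t_2\to0$. Replacing the endpoints by the positions at times $2t_2$ and $t-t_2$ changes $\nu$ by $o(1)$ in mean absolute value. Outside a negligible event, the new quantity depends only on the bars in $[t_2,t-t_2]$. By (13), applied at both ends, the law of these bars is asymptotically independent of $(\pi_0,\pi')$. So the conditional mean of $\nu$ also concentrates.

The empirical law of initial and final positions therefore converges in probability to the Brownian one. Averages over $n$-tuples of spins are integrals against its $n$-th power, up to $O(1/N)$. They converge to the averages for $n$ independent Brownian motions.

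### E. Low-energy structure

Fix $n\ge1$ and the sector $M=M_0-n$. A symmetric function $v$ on $\mathbb T^n$ defines a state $v(\pi)$ of the unpaired spins. Its amplitude for $u_1,\dots,u_n$ to be down is $\binom Nn^{-1/2}v(\xi_{u_1},\dots,\xi_{u_n})$.

Let $\mathsf h=-(2\pi)^{-2}\sum\partial_{\xi_i}^2$ act on symmetric functions. Its eigenfunctions are symmetrized plane waves, with eigenvalues $\sum j_i^2$ and $j_i\in\mathbb Z$. Let $v_1,\dots,v_d$ be those with eigenvalue below $K$.

**All predicted levels occur.** The states $\Phi_v=\sum_\pi\varphi(\pi)|\pi;v(\pi)\rangle$ are physical. By Section IV D, for every $\tau\ge0$,
$$\langle\Phi_{v_i}|e^{-\tau\bar H/\gamma}|\Phi_{v_l}\rangle\longrightarrow\langle v_i,e^{-\tau\mathsf h}v_l\rangle. \tag{21}$$
These states are thus asymptotically orthonormal, and their spectral measures concentrate at the predicted energies. Each has exactly the momentum of its plane wave. In particular, there are at least $d$ levels below $K\gamma$.

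**Low-energy states depend only on positions.** Suppose $\sup|F|=1$ and $\sup|\mathcal GF|\le C\gamma$. Divide $\mathbb T$ into $J$ equal intervals, and let $\Pi$ symmetrize the unpaired spins within each. Outside a negligible set, each interval contains at most $2N/J$ of them. Summing (18) over the intervals and using (17) gives
$$\mathbb E_\mu|F-\Pi F|\le CJ^{-1/2}+o(1).$$
Moreover, $\Pi F(\pi)=v^\pi(\pi)$ for a step function $v^\pi$, bounded in terms of $J$ and $n$. On the exceptional set we put $v^\pi=0$.

Now use $F=P_{t_1}F+o(1)$. During the time $t_1$, only a vanishing fraction of the spins changes interval. By (12), $\mathbb E_\pi v^{\pi_{t_1}}$ is close in $\mu$-mean to $v^{(J)}:=\mathbb E_\mu v^\pi$. Hence
$$\mathbb E_\mu|F(\pi)-v^{(J)}(\pi)|\le CJ^{-1/2}+o(1), \tag{22}$$
where the step function $v^{(J)}$ does not depend on $\pi$.

**There are no further levels.** Suppose there were $d+1$ independent eigenstates below $K\gamma$ along a sequence $L\to\infty$. Their spins are at most $M_0$. So their span contains a state with $\sup|F|=1$ and
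$$\mathbb E_\mu\langle v_i(\pi),F(\pi)\rangle=0\qquad(i\le d). \tag{23}$$

Any linear functional of $P_{\tau/\gamma}F$ solves
$$\prod_{i=1}^{d+1}(\partial_\tau+\lambda_i)f=0,\qquad0\le\lambda_i\le K. \tag{24}$$
By compactness, the initial derivatives of such a solution are at most $C(d,K)\sup_{[0,1]}|f|$. Since $P_t$ is a contraction in the supremum norm, $\sup|\mathcal GF|\le C\gamma$. Thus (16) and (22) apply.

Pass to a subsequence along which every $v^{(J)}$ converges. By (22), the limits form a Cauchy sequence in $L^2(\mathbb T^n)$ as $J\to\infty$. By (16), their limit $v_\infty$ has norm $1$.

Let $v$ be a symmetrized plane wave with eigenvalue $\lambda$. By (22) and Section IV D,
$$\mathbb E_\mu\langle v(\pi),P_{\tau/\gamma}F(\pi)\rangle\longrightarrow e^{-\lambda\tau}\langle v,v_\infty\rangle .$$
If $\lambda<K$, the coefficient vanishes by (23). If $\lambda>K$, it vanishes because the limit again solves an equation of the form (24). Hence $v_\infty=0$, a contradiction.

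There are therefore exactly $d$ levels below $K\gamma$ in this sector, with the energies and momenta given by (21). Subtracting the count for the sector $M_0-n+1$ removes the multisets containing a zero. What remains are the multiplets of spin $M_0-n$. By (a), only boundedly many $n$ contribute.

The lowest excited multiplets correspond to $\{1\}$ and $\{-1\}$, and are degenerate by reflection. So $\gamma_L=\gamma$ for large $L$. Together with (19), this proves (b) and (c).

## V. CONCLUSION

Reference [1] proposed that the alternating chain behaves as a ferromagnet at its lowest energies. We have proved this for the entire spectrum on the scale of the finite-size gap:

- Every spin sector below the ground-state spin obeys $E-E_0\ge cn/L^2$. By (2), this order is attained for each fixed $n$.
- Quantum fluctuations affect only the overall scale $\gamma_L$. The limiting level ratios and the quantum numbers are those of linear spin-wave theory.
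- Magnon bound states produce no additional levels on this scale.

We have not proved that $L^2\gamma_L$ converges, and the constants $c$ and $C$ have not been evaluated. The chains with $S-s=1/2$ and $S\ge3/2$ are not covered. For them only the bound on $\Delta$ is missing from our argument, since Sections III C and IV apply to all $S>s$ once it is available.
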